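\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\KK}{\mathbb K}\newcommand{\OO}{\mathbb O}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}\newcommand{\fU}{\mathfrak U}\newcommand{\fq}{\mathfrak q}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\pr}{pr}

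\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{On Mazur's finite generation conjecture for twists of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field $k$, and let $p$ be a prime. A conjecture of Mazur predicts that $A(k(\mu_{p^\infty}))$ is finitely generated. We prove it for the twists of $A$ by almost all cyclic extensions of $k$ of degree $p$, with no hypothesis on $k$, on $A[p]$, or on the reduction of $A$ above $p$. For $p=2$ this covers $100\%$ of the quadratic twists, and also the twists by $100\%$ of the rational primes. The result follows from an exact formula for the dimensions of the Bloch--Kato Selmer groups of the cyclotomic twists of an irreducible de Rham representation, valid after twisting by almost any character of order $p$.
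\end{abstract}

\maketitle

\section{Introduction}

A conjecture going back to Mazur \cite{Ma} asserts that an abelian variety over a number field $k$ has a finitely generated group of points over $k(\mu_{p^\infty})$. In this paper we prove it for almost every twist of degree $p$ of an arbitrary abelian variety. No $L$-function or Euler system is used, and the primes above $p$ may be ramified in $k$ and of non-ordinary or bad reduction.

We begin with the statement for Galois representations. Let $V$ be a continuous finite dimensional $\overline\Q_p$-representation of $G_k$. We call $V$ \emph{geometric} if it is unramified outside a finite set of places and de Rham at the places above $p$. Write $H^1_f(k,V)$ for its Bloch--Kato Selmer group \cite{BK} and $G_v$ for a decomposition group at $v$, and put
\[
d_p(V)=\sum_{v\mid p}\dim D_{\rm dR}(V|_{G_v})/\mathrm{Fil}^0,\qquad
d_\infty(V)=\sum_{v\mid\infty}\dim V^{G_v},\qquad \delta(V)=d_p(V)-d_\infty(V),
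\]
all dimensions being over $\overline\Q_p$. Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension $\Q_\infty/\Q$. Characters of $\Gamma$ are also regarded as characters of $G_k$.

A set $\mathcal B$ of characters of $G_k$ of order $p$ will be called \emph{negligible} if it has the following two properties.
\begin{itemize}
\item[(a)] It has density zero among all characters of order $p$, ordered by the norm of the conductor.
\item[(b)] Let $S$ be any finite set of places. The primes $\fq\notin S$ such that some $\chi\in\mathcal B$ is ramified at $\fq$ and unramified outside $S\cup\{\fq\}$ have natural density zero.
\end{itemize}

\begin{thm}\label{main}
Let $V$ be an irreducible geometric representation of $G_k$. For every character $\chi$ of order $p$ outside a negligible set, we have
\begin{equation}\label{formula}
\dim H^1_f(k,V\otimes\chi\eta)=\max\{0,\delta(V\otimes\chi)\}
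\end{equation}
for all but finitely many characters $\eta$ of $\Gamma$ of finite order.
\end{thm}

Let $A/k$ be an abelian variety, and let $\chi$ be a character of order $p$ cutting out the field $K$. Let $A^\chi$ be the kernel of the trace map $\Res_{K/k}A\to A$. It is an abelian variety of dimension $(p-1)\dim A$. When $p=2$ it is the usual quadratic twist.

\begin{thm}\label{av}
Let $A$ be any abelian variety over any number field $k$, and let $p$ be any prime. For every character $\chi$ of order $p$ outside a negligible set, (i) the $\Z_p$-corank of $\Sel_{p^\infty}(A^\chi/k(\mu_{p^n}))$ is bounded as $n\to\infty$, and (ii) the group $A^\chi(k(\mu_{p^\infty}))$ is finitely generated.
\end{thm}

\noindent We do not show that the exceptional set is empty, so Mazur's conjecture for a prescribed abelian variety is not settled here. The proof also gives no bound for the layer at which the rank stabilizes.

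Mazur's conjecture is known for quotients of the Jacobians $J_1(N)$ over abelian extensions of $\Q$, by Kato \cite{Ka} and Rohrlich \cite{Ro}. Theorem~\ref{main} is an analogue for Selmer groups of Rohrlich's non-vanishing theorem. Over a general number field, Mazur's control theorem proves finite generation over the cyclotomic $\Z_p$-extension when the reduction above $p$ is good ordinary and $\Sel_{p^\infty}(A/k)$ is finite. For $p=2$, the work of Smith \cite{Sm2} supplies this finiteness for a positive proportion of the members of many quadratic twist families. That route does not reach twists of positive Selmer corank, or non-ordinary primes. In the non-ordinary case, Lei--Ponsinet \cite{LP} and Lei--Lim \cite{LL} bound the rank under local restrictions, assuming that certain signed Selmer groups are cotorsion. Kim \cite{Kim} studies the growth of the rank over ramified fields.

The proof starts from the fact that all twists of order $p$ agree modulo $1-\zeta_p$. Combining this with Nakayama's lemma is the standard way to compare Iwasawa modules across an extension of degree $p$; see \cite{Kida}, and \cite[\S2]{Li}, where it is applied to quadratic twists of Gross curves. We carry the comparison one step further, over a ring with the infinite residue field $\F_p((T))$. The first order term is a vector $c(\chi)$ over this field. It is a sum of values of a function on Frobenius elements, and these values are Zariski dense. The cochain computation and the use of commutators at this point are adapted from Smith's governing fields for the Cassels--Tate pairing \cite{Sm1}; see also Morgan \cite{Mo}. On the other hand, we show that $c(\chi)$ lies on a fixed hypersurface whenever \eqref{formula} fails infinitely often. The obstacle here is that the local conditions $H^1_f$ above $p$ move with $\eta$. Using the reciprocity law of Cherbonnier--Colmez and a theorem of Colmez, we prove that they have only finitely many limits.

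The local result and the other tools are in \S2. Theorem~\ref{main} is proved in \S3 and Theorem~\ref{av} in \S4. In \S5 we give applications to prime twists, to hyperelliptic curves and to Mazur's cotorsion conjecture.

\section{Preliminaries}

Fix a primitive $p$-th root of unity $\zeta\in\overline\Q_p$, and put $\cO=\Z_p[\zeta]$, $E_0=\Q_p(\zeta)$ and $\pi=\zeta-1$. Fix a generator $\gamma$ of $\Gamma$ and write $\Lambda=\cO[[\Gamma]]=\cO[[T]]$, with $T=\gamma-1$. Let $R$ be the localization of $\Lambda$ at the prime ideal $\pi\Lambda$. It is a discrete valuation ring, with fraction field $\cK$ say, and with residue field $\F=\F_p((T))$. Let $\kappa:G_k\to\Gamma\subset\Lambda^\times$ be the inverse of the tautological character.

Let $\cA$ be an $\cO$-algebra which is free of finite rank as an $\cO$-module. Let $\rho:G_k\to\cA^\times$ be a continuous homomorphism whose image spans $\cA$. We assume that $\rho$ is unramified outside a finite set $S$ containing the places above $p$ and $\infty$. The letter $\Sigma$ denotes a finite set of places containing $S$ and the ramified primes of the characters under discussion, and $G_\Sigma$ is the Galois group of the maximal extension of $k$ unramified outside $\Sigma$.

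Put $B=\cA\otimes_\cO R$. By a \emph{module} we mean a finitely generated left $B$-module. For a module $W$ and a character $\chi:G_k\to\langle\zeta\rangle$, let $W(\chi)$ be $W$ with $g$ acting as $\chi(g)\rho(g)\kappa(g)$. If $\pi W=0$, this action does not depend on $\chi$. A cochain with values in $W$ is a continuous map into a finitely generated $\cA\otimes\Lambda$-submodule. Thus the cohomology of $W$ is the localization of the continuous cohomology of a compact module, and short exact sequences of modules give short exact sequences of cochain complexes.

\begin{lem}\label{basic}
(i) If $b\in\cA$ and $\kappa(g)\ne1$, then $b\kappa(g)-1$ has an inverse in $R[b]\subset B$.

(ii) If $v$ is finite, then $H^0(G_v,W(\chi))=H^2(G_v,W(\chi))=0$. If moreover $v\nmid p$, then $H^1(G_v,W(\chi))=0$.

(iii) The groups $H^i(G_\Sigma,W(\chi))$ do not change when $\Sigma$ is enlarged.

(iv) The map $H^i(G_\Sigma,W(\chi))\to\bigoplus_{v\in S}H^i(G_v,W(\chi))$ is surjective for $i=2$ and injective for $i=3$.
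\end{lem}

\begin{proof}
The image of $\kappa(g)$ in $\F$ is transcendental over $\F_p$. Modulo $\pi$, the determinant of $b\kappa(g)-1$ on $B$ is a polynomial in this element, with coefficients in $\F_p$ and constant term $\pm1$. So the determinant is a unit of $R$, and (i) follows from the Cayley--Hamilton theorem.

For finite $v$, the group $G_v$ contains an element with $\kappa(g)\ne1$. If $v\nmid p$, any Frobenius lift is such an element. By local duality, $H^2$ is the group of coinvariants of $W(\chi)(-1)$. If $v\nmid p$, then $H^1$ is an extension formed from the Frobenius coinvariants of $W(\chi)^{I_v}$ and the Frobenius invariants of $W(\chi)_{I_v}(-1)$. Hence (i) gives (ii). It also gives (iii), since the third terms of the localization sequence are cohomology groups of $W(\chi)(-1)$ over the residue fields of the added primes. In (iv) only the real places contribute, by (ii), and the assertion is part of the Poitou--Tate theorems \cite[I.4]{Mi}.
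\end{proof}

We shall use global duality in the following form. Suppose that $\pi W=0$, and put $\F(1)=\F\otimes\mu_p$ and $W^*=\Hom_\F(W,\F(1))$. Let $H^2_c(G_\Sigma,W)$ be the group of systems $(f,(f_v)_{v\in\Sigma})$, where $f$ is a $2$-cocycle of $G_\Sigma$ and $df_v=f|_{G_v}$, modulo those of the form $(dy,(y|_{G_v}+dw_v))$. For a $1$-cocycle $z$ with values in $W^*$, we can write $f\cup z=d\epsilon$ on $G_\Sigma$. Then
\begin{equation}\label{PT}
\big((f,(f_v)),z\big)\longmapsto\sum_{v\in\Sigma}\inv_v(f_v\cup z-\epsilon)
\end{equation}
is a perfect pairing $H^2_c(G_\Sigma,W)\times H^1(G_\Sigma,W^*)\to\F$. This is Poitou--Tate duality \cite[I.4.10]{Mi}, applied to a lattice modulo $T^n$, followed by passage to the limit and inversion of $T$.

By Lemma~\ref{basic}, the group $H^2_c(G_\Sigma,W)$ is unchanged if we forget the $f_v$ with $v\notin S$, and it is independent of $\Sigma$. We denote it by $H^2_c(W)$. The pairing is also independent of $\Sigma$, because a class for $G_S$ extends by unramified cochains $f_v$, which contribute zero to \eqref{PT}.

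The next lemma is standard.

\begin{lem}\label{haar}
Let $C$ be a compact subgroup of $\F^r$ which is Zariski dense. Then the zeros in $C$ of a non-zero polynomial form a set of Haar measure zero.
\end{lem}

\begin{proof}
Let $Z$ be an irreducible subvariety of least dimension which meets $C$ in a set of positive measure. Distinct translates of $Z$ by elements of $C$ intersect in null sets, so there are only finitely many of them. Their union contains $C$. Hence $Z$ is the whole space.
\end{proof}

We next set up a way of taking limits over characters of $\Gamma$. Let $\Omega$ be the set of non-trivial characters of $\Gamma$ of finite order. For $\eta\in\Omega$, let $v_\eta$ be the normalized valuation of the field $E_0(\eta)$ generated by the values of $\eta$. The element $t_\eta=\eta(\gamma)-1$ is a uniformizer. Given a non-principal ultrafilter $\fU$ on $\Omega$, form the ultraproducts
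\[
\KK=\prod\nolimits_\fU E_0(\eta),\qquad \KK_j=\prod\nolimits_\fU E_0(\eta^{p^j})\subset\KK\quad(j\ge0).
\]
Let $\OO\subset\KK$ consist of the classes of families $(x_\eta)$ with $v_\eta(x_\eta)$ bounded below. Put $\F^{(j)}=\F_p((T^{p^j}))$.

Let $R^\dagger\supset R$ be the ring of series $\sum_{i\in\Z}a_iT^i$, with $a_i\in\cO$, which converge on some annulus $r\le|T|<1$. It is a discrete valuation ring with uniformizer $\pi$ and residue field $\F$. Let $R_j^\dagger\subset R^\dagger$ be the ring defined in the same way with $\gamma^{p^j}-1$ in place of $T$. Its residue field is $\F^{(j)}$, and $R^\dagger$ is free over it, with basis $\gamma^i$ for $0\le i<p^j$. Write $\cK^\dagger$ and $\cK_j^\dagger$ for the fraction fields.

\begin{lem}\label{ultra}
(i) $\OO$ is a valuation ring of $\KK$ with residue field $\F$, and the image of $\OO\cap\KK_j$ in $\F$ is $\F^{(j)}$. (ii) Evaluation at $T=t_\eta$ embeds $\cK^\dagger$ in $\KK$. It sends $\cK_j^\dagger$ into $\KK_j$ and $R^\dagger$ into $\OO$, compatibly with the reduction maps to $\F$.
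\end{lem}

\begin{proof}
For $x\in\KK^\times$, one of $x$ and $x^{-1}$ lies in $\OO$. For $x\in\OO$, write $x_\eta=\sum_{i\ge-C}a_i(\eta)t_\eta^i$ with digits in $\{0,\dots,p-1\}$, and send $x$ to $\sum_i(\lim_\fU a_i)T^i$. This is a surjective ring homomorphism to $\F$, because $v_\eta(p)\to\infty$ along $\fU$. Expanding instead in $\eta(\gamma)^{p^j}-1\equiv t_\eta^{p^j}\bmod p$ gives the rest of (i).

For a series in $R^\dagger$, we have $\mathrm{ord}_\pi(a_{-i})\ge ci$ for some $c>0$ and all large $i$. Hence the sum of the terms $a_it_\eta^i$ with $\pi\mid a_i$ has valuation tending to infinity. Only finitely many of the other terms have $i<0$. This gives (ii).
\end{proof}

In particular, a line in $\KK^M$ has a \emph{reduction} in $\mathbb P^{M-1}(\F)$. It is obtained from a generator with coordinates in $\OO$, one of which is a unit.

Now let $V$ be a geometric representation on an $E_0$-vector space, with a stable lattice $V_0$. Take $\cA$ to be the $\cO$-span of the image of $G_k$ in $\End(V_0)$. Let $V_{\chi,\eta}$ be $V\otimes_{E_0}E_0(\eta)$ twisted by $\chi\eta^{-1}$. Let $G$ be $G_\Sigma$ or $G_v$. The $\Lambda$-modules $H^i(G,(V_0\otimes\Lambda)(\chi))$ are finitely generated, and the kernel of $\eta$ on $\Lambda$ is principal. So the long exact cohomology sequence gives
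\begin{equation}\label{spec}
H^i(G,(V_0\otimes\Lambda)(\chi))\otimes_{\Lambda,\eta}E_0(\eta)\cong H^i(G,V_{\chi,\eta})
\end{equation}
for all but finitely many $\eta$. Fix a character $\chi_0:G_k\to\langle\zeta\rangle$, and put
\[
\cL=\bigoplus_{v\mid p}H^1(G_v,(V_0\otimes\Lambda)(\chi_0))\otimes_\Lambda\cK .
\]
By \eqref{spec}, $\cL\otimes_\cK\KK$ is the ultraproduct of the spaces $\bigoplus_{v\mid p}H^1(G_v,V_{\chi_0,\eta})$. It contains
\[
Y_\fU=\prod\nolimits_\fU\ \bigoplus_{v\mid p}H^1_f(G_v,V_{\chi_0,\eta}).
\]
By \cite[3.8.4]{BK}, the dimension $\nu$ of $Y_\fU$ is $\sum_{v\mid p}\dim_{E_0}D_{\rm dR}(V|_{G_v})/\mathrm{Fil}^0$, which is independent of $\fU$.

\begin{prop}\label{local}
For every $j\ge0$ there is a basis of $\cL\otimes_\cK\cK^\dagger$ with the following property. For every $\fU$, the subspace $Y_\fU$ is defined in this basis by linear equations with coefficients in $\KK_j$.
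\end{prop}

\begin{proof}
Let $U$ be the sum over $v\mid p$ of the inductions of $V\otimes\chi_0$ from $G_v$ to $G_{\Q_p}$. It is de Rham. Write $\Gal(\Q_p(\mu_{p^\infty})/\Q_p)=\Z_p^\times=\Delta\times\Gamma$, with $\Delta$ finite, and let $\sigma_b$ be the element corresponding to $b\in\Z_p^\times$. By Shapiro's lemma, which respects $H^1_f$, we have $\cL=H^1_{\rm Iw}(\Q_p,U)_\Delta\otimes_\Lambda\cK$. Let $D^\dagger$ be the overconvergent $(\varphi,\Gamma)$-module of $U$, over the bounded Robba ring in a variable $X$. We use three known results.

\begin{enumerate}
\item There is an equivariant isomorphism $H^1_{\rm Iw}(\Q_p,U)\cong(D^\dagger)^{\psi=1}$ \cite[II.1.3, III.3.2]{CC}.
\item For $y\in D^\dagger$ and $n$ large, $\varphi^{-n}y$ is defined and lies in $\Q_p(\mu_{p^n})((t))\otimes_{\Q_p}D_{\rm dR}(U)$. Let $\partial$ denote the coefficient of $t^0$. If $\psi x=x$, then $\partial\varphi^{-n}x=p^n\exp^*(x_n)$ for large $n$, where $x_n$ is the image of $x$ in $H^1(\Q_p(\mu_{p^n}),U)$ \cite[IV.2.1]{CC}.
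\item The operator $\gamma-1$ is invertible on $(D^\dagger)^{\psi=0}$, and the action of $\cO[T,T^{-1}]$ extends by continuity, on each sufficiently thin annulus, to an action of $\cK^\dagger$. The map $1-\varphi$ induces an isomorphism
\[
(D^\dagger)^{\psi=1}\otimes_\Lambda\cK^\dagger\cong(D^\dagger)^{\psi=0}.
\]
This is due to Colmez \cite[\S V.1]{Co2}; see also \cite[\S VI.1]{Co1}.
\end{enumerate}
By (1) and (3), we may identify $\cL\otimes\cK^\dagger$ with $((D^\dagger)^{\psi=0})_\Delta$.

View $\eta$ as a primitive Dirichlet character, of conductor $p^n$ say. Dividing $\sum_b\eta(b)^{-1}\sigma_b$ by a Gauss sum gives a $\Q_p$-linear map
\[
\lambda_\eta:\Q_p(\mu_{p^n})\to E_0(\eta),\qquad \lambda_\eta(\zeta_{p^n}^b)=\eta(b)\quad(b\in\Z).
\]
It kills $\Q_p(\mu_{p^{n-1}})$ and satisfies $\lambda_\eta\sigma_b=\eta(b)\lambda_\eta$. For $y\in D^\dagger$ and all but finitely many $\eta$, put
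\[
\ell_\eta(y)=(\lambda_\eta\otimes1)\,\partial\varphi^{-n}y\ \in\ E_0(\eta)\otimes_{E_0}D_{\rm dR}(U).
\]
Let $\psi y=0$ and $f\in\cK^\dagger$. By continuity, $\ell_\eta(fy)=f(t_\eta)\ell_\eta(y)$ for large $n$. So the $\ell_\eta$ define a $\KK$-linear map $\ell:\cL\otimes\KK\to\KK\otimes_{E_0}D_{\rm dR}(U)$.

We claim that $\ker\ell=Y_\fU$. If $\psi x=x$, then $\ell_\eta(\varphi x)=0$. Hence, by (2), $\ell_\eta((1-\varphi)x)$ is the $\eta$-component of $\exp^*(x_n)$, up to a non-zero factor independent of $x$. Apply this to elements $x$ forming a basis of $\cL$. Since the kernel of $\exp^*$ is $H^1_g$, we find that $\ker\ell$ is the ultraproduct of the spaces $H^1_g(\Q_p,U\otimes\eta^{-1})$. The quotient $H^1_g/H^1_f$ vanishes when $D_{\rm cris}(U^\vee(1)\otimes\eta)=0$, by \cite[3.8]{BK}. This holds for all but finitely many $\eta$, because the crystalline module of $U^\vee(1)$ over $\Q_p(\mu_{p^n})$ has bounded dimension, and so involves boundedly many characters. The claim follows.

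Finally,
\[
(D^\dagger)^{\psi=0}=\bigoplus_{b\in(\Z/p^{j+2})^\times}(1+X)^b\varphi^{j+2}(D^\dagger)
=\sum_b\sigma_b\big((1+X)\varphi^{j+2}(D^\dagger)\big).
\]
Therefore $\cL\otimes\cK^\dagger$ has a basis consisting of images of elements $y=(1+X)\varphi^{j+2}(z)$. For such an element,
\[
\varphi^{-n}y=\zeta_{p^n}\exp(t/p^n)\,\varphi^{-(n-j-2)}z .
\]
So $\partial\varphi^{-n}y$ is a combination, with coefficients in $D_{\rm dR}(U)$, of the $\zeta_{p^n}^b$ with $b\equiv1\bmod p^{j+2}$. Each such $b$ is a $p^j$-th power in $\Z_p^\times$, whence $\eta(b)\in E_0(\eta^{p^j})$. Thus the matrix of $\ell$ in this basis has entries in $\KK_j$.
\end{proof}

\begin{cor}\label{finite}
Let $F:\bigwedge^\nu\cL\to\cK^M$ be a $\cK$-linear map. Let $\fU$ run over the non-principal ultrafilters for which $F(\bigwedge^\nu Y_\fU)\ne0$. Then the lines $F(\bigwedge^\nu Y_\fU)$ have only finitely many reductions in $\mathbb P^{M-1}(\F)$.
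\end{cor}

\begin{proof}
Put $J=\dim\bigwedge^\nu\cL$, and fix $j$. Apply $F$ to the $J$ exterior products of the basis in Proposition~\ref{local}, and take the $\cK_j^\dagger$-span of the images. Its intersection with $(R^\dagger)^M$ is a saturated, finitely generated $R_j^\dagger$-submodule. So the span has a basis $f_1,\dots,f_{J'}\in(R^\dagger)^M$, with $J'\le J$, whose reductions are linearly independent over $\F^{(j)}$. Let $Z_j\subset\F^M$ be the $\F^{(j)}$-span of these reductions. It does not depend on $\fU$.

By Proposition~\ref{local}, the line $F(\bigwedge^\nu Y_\fU)$ is spanned by some $\sum w_if_i$ with $w_i\in\KK_j$. Scale the $w_i$ so that they lie in $\OO$ and one of them is $1$. Lemma~\ref{ultra} then shows that the reduction of the line is represented by a non-zero vector of $Z_j$.

After multiplication by a power of $T^{p^j}$, this vector has $T$-adic valuation in $[0,p^j)$. The class modulo $T^{p^j}$ of the corresponding projective point is then determined by the vector modulo $T^{2p^j}$. Since $Z_j\cap\F_p[[T]]^M$ is free of rank at most $J$ over $\F_p[[T^{p^j}]]$, there are at most $p^{2J}$ possibilities. This bound is independent of $j$, and finitely many distinct projective points remain distinct modulo $T^{p^j}$ for large $j$. Hence there are at most $p^{2J}$ reductions.
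\end{proof}

\section{Proof of Theorem \ref{main}}

Choose a model of the given representation over a finite extension $E$ of $E_0$, and denote it again by $V$. It is absolutely irreducible, and $\dim V$ will mean $\dim_EV$. We apply \S2 to $V$ regarded as an $E_0$-vector space. The set $S$ may be taken as large as we please.

There are only finitely many possibilities for the restrictions of a character of order $p$ to the groups $G_v$ with $v\in S$. So we fix $\chi_0$, and consider the set $\cX$ of characters of order $p$ which agree with $\chi_0$ on these groups. Put $\delta=\delta(V\otimes\chi_0)$ and $\delta^+=\max\{0,\delta\}$. Then $\delta(V\otimes\chi\eta)=\delta$ for all $\chi\in\cX$ and all $\eta$. Call $\chi\in\cX$ \emph{exceptional} if \eqref{formula} fails for infinitely many $\eta$. Put
\[
\cH_\chi=H^1(G_\Sigma,(V_0\otimes R)(\chi))\otimes_R\cK,\qquad \loc_\chi:\cH_\chi\to\cL .
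\]

\begin{lem}\label{lower}
If $\chi$ is exceptional, there is a non-principal ultrafilter $\fU$ such that the inverse image of $Y_\fU$ in $\cH_\chi\otimes\KK$ has dimension greater than $[E:E_0]\delta^+$.
\end{lem}

\begin{proof}
Write $V'=V\otimes_E\overline\Q_p(\chi\eta^{-1})$, and exclude finitely many $\eta$. By Lemma~\ref{basic} and \eqref{spec}, $H^1_f(k,V')$ is the kernel of
\[
H^1(G_\Sigma,V')\to\bigoplus_{v\mid p}H^1(G_v,V')/H^1_f(G_v,V').
\]
The Euler characteristic formulas of Tate, together with \cite[3.8.4]{BK}, give
\begin{equation}\label{euler}
\begin{gathered}
\dim H^1(G_\Sigma,V')-\dim H^2(G_\Sigma,V')=[k:\Q]\dim V-d_\infty(V\otimes\chi_0),\\
\sum_{v\mid p}\dim H^1(G_v,V')=[k:\Q]\dim V,\qquad \sum_{v\mid p}\dim H^1_f(G_v,V')=d_p(V).
\end{gathered}
\end{equation}
Hence $\dim H^1_f(k,V')\ge\delta^+$. The same holds with $V$ replaced by any of its conjugates over $E_0$. So, for exceptional $\chi$, the dimension of $H^1_f(k,V_{\chi,\eta})$ over $E_0(\eta)$ exceeds $[E:E_0]\delta^+$ on an infinite set of $\eta$. Take $\fU$ to contain this set, and use \eqref{spec}.
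\end{proof}

We now construct equations for $\cH_\chi$ whose size does not depend on $\chi$. Fix $g_0\in G_k$ with $\kappa(g_0)\ne1$. By Lemma~\ref{basic}(i), every class in $H^1(G_\Sigma,W(\chi))$ contains exactly one cocycle vanishing at $g_0$. There is a module $N_\chi$, with a universal cocycle $\xi_\chi:G_\Sigma\to N_\chi(\chi)$ vanishing at $g_0$, such that
\[
H^1(G_\Sigma,W(\chi))=\Hom_B(N_\chi,W)
\]
for all modules $W$. To construct it, take the completed base change of the augmentation ideal of $\cO[[G_\Sigma]]$ to $\cA\otimes\Lambda$ along $\chi\rho\kappa$. This is finitely generated by the topological Nakayama lemma, since $G_\Sigma$ has only finitely many $1$-cocycles in any finite module. Then localize, and divide by the element $g_0-1$.

By Lemma~\ref{basic}(iii), the module $N=N_\chi/\pi N_\chi$ and its universal cocycle $\xi:G_S\to N$ are independent of $\chi$. Choose $g_1,\dots,g_a\in G_k$ such that the $\xi(g_i)$ generate $N$. By Nakayama's lemma, the $\xi_\chi(g_i)$ generate $N_\chi$ for every $\chi$.

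For a module $W$, with the action of $W(\chi_0)$, consider the complex in degrees $1,2,3,\dots$
\[
C^1(G_\Sigma,W)\to C^2(G_\Sigma,W)\oplus W^{a+1}\oplus\bigoplus_{v\in S}C^1(G_v,W)
\to C^3(G_\Sigma,W)\oplus\bigoplus_{v\in S}C^2(G_v,W)\to\cdots
\]
The first map is $y\mapsto(dy,(y(g_i))_{0\le i\le a},(y|_{G_v}))$. The second is $(f,w,(f_v))\mapsto(df,(f|_{G_v}-df_v))$, and the complex continues as the usual mapping cone. Let $\cE(W)$ be its cohomology in degree $2$, and put $Z(W)=\bigoplus_{v\in S}Z^1(G_v,W)$. Using the global coboundaries to eliminate the coordinate belonging to $g_0$, we obtain an exact sequence
\begin{equation}\label{seq}
0\to H^1(G_\Sigma,W)\to W^a\oplus Z(W)\to\cE(W)\to H^2(G_\Sigma,W)\to\bigoplus_{v\in S}H^2(G_v,W).
\end{equation}
In particular $\cE(W)$ is finitely generated over $R$ and independent of $\Sigma$.

A cocycle vanishing at $g_0,\dots,g_a$ is zero. So the complex has no cohomology in degree $1$, and the map $L:Z(W)\to\cE(W)$ in \eqref{seq} is injective. By Lemma~\ref{basic}(iv) there is no cohomology in degree $3$ either. Hence $\cE$ is an exact functor, and
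\[
\cE(W)=Q\otimes_BW,
\]
where $Q=\cE(B)$ is a finitely generated projective right $B$-module. For $x\in Q^a$ and $w\in W^a$, write $x\cdot w=\sum x_i\otimes w_i$. By naturality, the map $W^a\to\cE(W)$ in \eqref{seq} is $w\mapsto m\cdot w$ for a fixed $m\in Q^a$. Let $Z_0(W)\subset Z(W)$ be the submodule of coboundaries. Comparing definitions, we see that
\begin{equation}\label{tangent}
\cT:=H^2_c(N)=\cE(N)\big/\big(m\cdot N^a+L(Z_0(N))\big).
\end{equation}
Put $\bar Q=Q/\pi Q$. Then $\bar x\mapsto\bar x\cdot(\xi(g_i))$ induces a surjection $\pr:\bar Q^a\to\cT$ of finite dimensional $\F$-vector spaces.

For $\chi\in\cX$, write $\chi=\chi_0\zeta^{-\alpha}$ with $\alpha\in\Hom(G_\Sigma,\F_p)$. Since $\alpha$ vanishes on $G_v$ for $v\in S$, we may define
\[
c(\chi)=\big(\alpha\cup\xi,(0)_{v\in S}\big)\in\cT .
\]

\begin{prop}\label{relation}
Let $\chi\in\cX$, and let $\bar x\in\bar Q^a$ be any element with $\pr(\bar x)=c(\chi)$. Then there are a lift $x\in Q^a$ of $\bar x$, a system of generators $n\in N_\chi^a$, and an element $z\in Z_0(N_\chi)$, such that
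\[
(m+\pi x)\cdot n+L\big((\xi_\chi|_{G_v})_v+z\big)=0\quad\text{in }\cE(N_\chi).
\]
\end{prop}

\begin{proof}
Put $\theta=\chi\chi_0^{-1}$, and regard $\xi_\chi$ as a cochain with values in $N_\chi(\chi_0)$. Its coboundary is $\pi f$, where
\[
f(g,g')=\frac{1-\theta(g)}{\pi}\,g\,\xi_\chi(g').
\]
The cochain $f$ is the cup product of the cocycle $(\theta^{-1}-1)/\pi\in Z^1(G_\Sigma,\cO(\theta^{-1}))$ with $\xi_\chi$, so it is a cocycle. It vanishes on $G_v$ for $v\in S$, and it reduces modulo $\pi$ to $\alpha\cup\xi$. Let $[f]\in\cE(N_\chi)$ be the class of $(f,0,0)$, and put $n_0=(\xi_\chi(g_i))_{1\le i\le a}$. The image of $\xi_\chi$ under the first map of the complex has class zero, which says that
\begin{equation}\label{rel0}
\pi[f]+m\cdot n_0+L\big((\xi_\chi|_{G_v})_v\big)=0 .
\end{equation}
Choose any lift $x'$ of $\bar x$. The elements $[f]$ and $x'\cdot n_0$ have the same image in $\cT$. By \eqref{tangent},
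\[
[f]\equiv x'\cdot n_0+m\cdot w+L(z')\pmod{\pi\cE(N_\chi)}
\]
for some $w\in N_\chi^a$ and $z'\in Z_0(N_\chi)$. Put $n=n_0+\pi w$ and $z=\pi z'$. By Nakayama's lemma, $n$ generates $N_\chi$. Now \eqref{rel0} gives
\[
(m+\pi x')\cdot n+L\big((\xi_\chi|_{G_v})_v+z\big)\in\pi^2\cE(N_\chi).
\]
Every element of $\cE(N_\chi)$ has the form $x''\cdot n$. So we obtain the required equation on changing $x'$ by a multiple of $\pi$.
\end{proof}

\begin{prop}\label{poly}
There is a non-zero polynomial $P$ on the $\F$-vector space $\cT$ such that $P(c(\chi))=0$ for every exceptional $\chi\in\cX$.
\end{prop}

\begin{proof}
Take $W=V_0\otimes R$, and put
\[
\cV=W\otimes_R\cK,\qquad \cM=\big(\cE(W)/L(Z_0(W))\big)\otimes_R\cK .
\]
Thus $\cM$ is a quotient of $Q\otimes_B\cV$. The groups $H^1(G_v,W(\chi_0))\otimes\cK$ vanish for $v\nmid p$, so $L$ identifies $\cL$ with a subspace of $\cM$. All these are vector spaces over $E\otimes_{E_0}\cK$. By \eqref{seq}, \eqref{spec} and \eqref{euler}, the dimension of $\cM$ over this field is $a\dim V+d_\infty(V\otimes\chi_0)$.

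Fix $\fU$. Each $x\in Q^a\otimes_R\KK$ defines a linear map
\[
\mu_x:\cV^a\otimes\KK\to(\cM\otimes\KK)/Y_\fU,\qquad w\mapsto(m+\pi x)\cdot w .
\]
Over an algebraic closure $\overline\KK$, this map is a direct sum indexed by the $E_0$-embeddings $\sigma:E\to\overline\KK$. The summand for $\sigma$ goes from a space $\cV_\sigma^a$ of dimension $a\dim V$ to a space of dimension $a\dim V-\delta$. Since $V$ is absolutely irreducible, $B\otimes\overline\KK\to\End(\cV_\sigma)$ is surjective. Hence so is
\[
Q\otimes_R\overline\KK\to Q\otimes_B\End(\cV_\sigma)=\Hom(\cV_\sigma,Q\otimes_B\cV_\sigma).
\]
As $\pi\ne0$ in $\KK$, each summand has maximal rank for $x$ in a non-empty Zariski open set. These open sets intersect. So the generic rank of $\mu_x$ is
\[
s=[E:E_0](a\dim V-\delta^+).
\]

For $\omega\in\bigwedge^\nu\cL$, let $F(\omega)$ be the polynomial function of $x$ whose value is the map
\[
\textstyle\bigwedge^s\cV^a\to\bigwedge^{s+\nu}\cM,\qquad
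w_1\wedge\dots\wedge w_s\mapsto\omega\wedge\big((m+\pi x)\cdot w_1\big)\wedge\dots\wedge\big((m+\pi x)\cdot w_s\big).
\]
Choose an $R$-basis of $Q^a$ and $\cK$-bases of the exterior powers, and list the coefficients of this polynomial. Then $F$ becomes a $\cK$-linear map $\bigwedge^\nu\cL\to\cK^M$, independent of $\fU$. If $\omega$ spans $\bigwedge^\nu Y_\fU$, then $F(\omega)(x)=0$ exactly when $\mu_x$ has rank less than $s$. In particular $F(\omega)\ne0$. Its reduction is a non-zero vector valued polynomial $\bar F_\fU$ on $\bar Q^a$, defined up to a scalar. By Corollary~\ref{finite}, the $\bar F_\fU$ lie, up to scalars, in a finite list $\bar F_1,\dots,\bar F_b$.

Let $\chi$ be exceptional, and take $\fU$ as in Lemma~\ref{lower}. Given any $\bar x\in\pr^{-1}(c(\chi))$, take $x$ and $n$ as in Proposition~\ref{relation}. Evaluation at $n$ is an injection of $\cH_\chi=\Hom_B(N_\chi,W)\otimes\cK$ into $\cV^a$. Applying $y\in\cH_\chi$ to the equation of that proposition gives
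\[
(m+\pi x)\cdot y(n)=-\loc_\chi(y)\quad\text{in }\cM .
\]
So the inverse image of $Y_\fU$ in $\cH_\chi\otimes\KK$ injects into $\ker\mu_x$. Hence $\mu_x$ has rank less than $s$, and $F(\omega)(x)=0$. Since $x$ has coordinates in $R\subset\OO$, it follows that $\bar F_\fU(\bar x)=0$. Thus one of the $\bar F_i$ vanishes on the whole fibre $\pr^{-1}(c(\chi))$.

The field $\F$ is infinite. So for each $i$ there is an affine section $s_i$ of $\pr$ passing through a point where $\bar F_i\ne0$. Let $P_i$ be a non-zero coordinate of $\bar F_i\circ s_i$, and take $P=\prod_iP_i$.
\end{proof}

It remains to show that $P(c(\chi))$ rarely vanishes. Choose cocycles representing a basis of $H^1(G_S,N^*)$, and regard them as a single cocycle $\xi'$ with values in $(N^*)^r$. By \eqref{PT}, pairing with $\xi'$ identifies $\cT$ with $\F^r$. Since $H^2(G_S,\F(1))=H^2(G_S,\mu_p)\otimes\F$, we may write
\begin{equation}\label{cup}
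\xi\cup\xi'=de+\sum_iu_ib_i .
\end{equation}
Here $e$ is a $1$-cochain of $G_S$ with values in $\F(1)^r$, the sum is finite, $u_i\in\F^r$, and the $b_i\in Z^2(G_S,\mu_p)$ are normalized. Let $\Phi\subset\F^r$ be the finite additive group generated by the $u_i$.

Let $G_1\subset G_S$ be the subgroup fixing $\mu_p$, and fix an isomorphism $\mu_p\cong\F_p$. For $g\in G_1$ with $\kappa(g)\ne1$, define
\[
h(g)=e(g)-\big\langle(g-1)^{-1}\xi(g),\,\xi'(g)\big\rangle\in\F^r .
\]
This is a continuous function of $g$. If a character of order $p$ is ramified at $\fq\notin S$, then $\Nm\fq\equiv1\bmod p$. So $h$ is defined at the Frobenius elements of such a prime.

\begin{prop}\label{frob}
Let $\chi=\chi_0\zeta^{-\alpha}\in\cX$. For each prime $\fq$ at which $\alpha$ is ramified, choose any Frobenius element $\sigma_\fq\in G_S$. Then
\[
c(\chi)\in\sum_\fq\alpha_\fq\,h(\sigma_\fq)+\Phi ,
\]
where $\alpha_\fq\in\F_p^\times$ depends only on the chosen decomposition group and on the restriction of $\alpha$ to inertia at $\fq$.
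\end{prop}

\begin{proof}
Take $\Sigma$ to consist of $S$ and these primes. Put $w_\fq=(\sigma_\fq-1)^{-1}\xi(\sigma_\fq)$, so that $\xi=dw_\fq$ on $G_\fq$. In $H^2_c(G_\Sigma,N)$, the class $c(\chi)$ is given by $\alpha\cup\xi$, with the local cochains $0$ at $v\in S$ and $-\alpha\cup w_\fq$ at $\fq$.

The class of $\alpha\cup b_i$ in $H^3(G_\Sigma,\mu_p)$ is trivial at the real places, and hence trivial. Write $\alpha\cup b_i=d\epsilon_i$. By \eqref{cup}, we may take $\epsilon=\sum u_i\epsilon_i-\alpha\cup e$ in \eqref{PT}. On $G_\fq$ we also have $b_i=d\beta_{i,\fq}$, with $\beta_{i,\fq}$ an unramified cochain. Rearranging \eqref{PT}, we find
\begin{align*}
c(\chi)={}&\sum_\fq\inv_\fq\Big(\alpha\cup\Big(e-w_\fq\cup\xi'+\sum_iu_i\beta_{i,\fq}\Big)\Big)\\
&-\sum_iu_i\Big(\sum_{v\in S}\inv_v(\epsilon_i)+\sum_\fq\inv_\fq(\epsilon_i+\alpha\cup\beta_{i,\fq})\Big).
\end{align*}
Every invariant in the second line is that of a cocycle with values in $\mu_p$, so the second line lies in $\Phi$. By \eqref{cup}, the cochain $e-w_\fq\cup\xi'+\sum u_i\beta_{i,\fq}$ is an unramified homomorphism on $G_\fq$. Its value at $\sigma_\fq$ lies in $h(\sigma_\fq)+\Phi$. Finally, local class field theory gives $\inv_\fq(\alpha\cup y)=\alpha_\fq\,y(\sigma_\fq)$ for every unramified homomorphism $y$, with $\alpha_\fq$ as stated.
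\end{proof}

\begin{lem}\label{null}
For every non-zero polynomial $P'$ on $\F^r$, the set
\[
Z_{P'}=\{g\in G_1:\ \kappa(g)=1\ \text{ or }\ P'(h(g))=0\}
\]
has Haar measure zero.
\end{lem}

\begin{proof}
Choose a finite Galois extension $k_1/k$, unramified outside $S$ and containing $\mu_p$, such that $\rho\bmod\pi$ and the $b_i$ factor through $\Gal(k_1/k)$. Let $H\subset G_S$ be the subgroup fixing $k_1\Q_\infty$. It acts trivially on $N$ and $N^*$, so $\xi$ and $\xi'$ are homomorphisms on $H$. Choose $\gamma_1\in G_S$ fixing $k_1$, with $\kappa(\gamma_1)\ne1$. It is central in $G_S/H$. It acts on $N$ as a scalar $\tau\in\F^\times$ of infinite order, and on $N^*$ as $\tau^{-1}$.

Let $y$ be a cocycle with values in a quotient of $N$, and suppose that it vanishes on $H$. Then $(\tau-1)y(g)=(g-1)y(\gamma_1)$, so $y$ is a coboundary. The same holds for $N^*$. Now the $\F$-span $N'$ of $\xi(H)$ is $G_S$-stable, and hence is a $B$-submodule. The cocycle $\xi$ becomes a coboundary in $N/N'$, so $N'=N$ by the universal property. Moreover, no non-trivial linear combination of the components of $\xi'$ vanishes on $H$. It follows that
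\begin{equation}\label{span}
\text{the vectors }\langle\xi(g),\xi'(g')\rangle,\text{ with }g,g'\in H,\text{ span }\F^r .
\end{equation}

For $g\in G_1$ and $g'\in H$, equation \eqref{cup} reads
\begin{equation}\label{heis}
e(gg')=e(g)+e(g')-\langle\xi(g),g\xi'(g')\rangle .
\end{equation}
Let $H'$ be the closed commutator subgroup of $H$. Both $\xi$ and $\xi'$ vanish on $H'$. By \eqref{heis}, $e$ is a homomorphism on $H'$, and
\begin{equation}\label{translate}
h(gz)=h(g)+e(z)\qquad(z\in H').
\end{equation}
We claim that the compact group $C=e(H')$ is Zariski dense in $\F^r$. Take $g,g'\in H$, and put $x=\langle\xi(g),\xi'(g')\rangle$ and $x'=\langle\xi(g'),\xi'(g)\rangle$. By \eqref{heis}, $x-x'=e(g'g)-e(gg')\in C$. Replacing $g$ by $\gamma_1^ng\gamma_1^{-n}$, we get $\tau^nx-\tau^{-n}x'\in C$ for all $n$. The Zariski closure of $C$ is a group, so it contains
\[
(s_1+s_2)x-(s_1^{-1}+s_2^{-1})x'
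\]
for all non-zero $s_1,s_2$ in an algebraic closure of $\F$. The two coefficients are algebraically independent functions of $(s_1,s_2)$. Hence the closure contains the line through $x$, and the claim follows from \eqref{span}.

By \eqref{translate} and Lemma~\ref{haar}, $Z_{P'}$ meets each coset $gH'$ with $\kappa(g)\ne1$ in a null set of that coset. The kernel of $\kappa$ has measure zero, so Fubini's theorem completes the proof.
\end{proof}

\begin{cor}\label{cheb}
Fix $D$. For a non-zero polynomial $P'$ of degree at most $D$, consider the primes $\fq\notin S$ all of whose Frobenius elements lie in $Z_{P'}$. The number of these with $\Nm\fq\le x$ is $o(x/\log x)$, uniformly in $P'$.
\end{cor}

\begin{proof}
Up to scalars, these polynomials form a projective space over the local field $\F$, which is compact. The set of pairs $(P',g)$ with $g\in Z_{P'}$ is closed. Let $\varepsilon>0$. By Lemma~\ref{null}, each $Z_{P'}$ lies in an open and closed subset of $G_S$ of measure less than $\varepsilon$, and the same subset serves for all nearby polynomials. So finitely many such subsets serve for all $P'$. Apply the Chebotarev density theorem to each of them.
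\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Order the primes outside $S$ by increasing norm, breaking ties arbitrarily. Fix $\varepsilon>0$ and a large number $x_0$, exceeding the norms of the primes at which $\chi_0$ is ramified. Discard the finitely many $\chi\in\cX$ which are unramified at every prime outside $S$ of norm greater than $x_0$. For each remaining $\chi$, let $\fq(\chi)$ be its last ramified prime. Define the \emph{tail} of $\chi$ to be the list of its other ramified primes outside $S$, together with its restrictions to their inertia groups. At most $C_1=(p-1)\#\Hom(G_S,\F_p)$ characters have a given tail and a given last prime.

Fix a tail. By Proposition~\ref{frob}, there is a vector $c'\in\F^r$ such that
\[
c(\chi)\in c'+\F_p^\times h(\sigma)+\Phi
\]
for every $\chi$ with this tail and every Frobenius element $\sigma$ of $\fq(\chi)$. If $\chi$ is exceptional, Proposition~\ref{poly} shows that all these $\sigma$ lie in $Z_{P'}$, where
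\[
P'(y)=\prod_{b\in\F_p^\times}\prod_{u\in\Phi}P(c'+by+u).
\]
The degree of $P'$ is independent of the tail. By Corollary~\ref{cheb}, if $x_0$ is large enough, then for every tail and every $x\ge x_0$,
\begin{equation}\label{upper}
\#\{\chi\text{ exceptional with this tail}:\ \Nm\fq(\chi)\le x\}\le C_1\varepsilon\,x/\log x .
\end{equation}
Since $S$ was arbitrary, the case of the empty tail gives property (b) in the definition of a negligible set.

For (a) we need a lower bound as well. Let $k_2/k$ be a finite Galois extension, unramified outside $S$, which contains $\mu_p$ and splits every class in $H^1(G_S,\mu_p)$. Suppose that $\chi$ has last prime $\fq$, and let $\fq'$ be a later prime with the same Frobenius class in $\Gal(k_2/k)$. Under the local Tate pairings, the ramified characters of order $p$ at $\fq$ and those at $\fq'$ define the same set of linear forms on $H^1(G_S,\mu_p)$. By Poitou--Tate duality, there is therefore a character $\theta$ of order $p$, unramified outside $S\cup\{\fq,\fq'\}$, which is trivial on $G_v$ for $v\in S$, equals $\chi^{-1}$ on inertia at $\fq$, and is ramified at $\fq'$. Then $\chi\theta\in\cX$ has the same tail as $\chi$, and its last prime is $\fq'$.

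Apply the Chebotarev theorem to the primes with $x<\Nm\fq'\le2x$. For $x_0$ large, we obtain a constant $C_2>0$, independent of $\varepsilon$, with the following property. If a tail occurs with a last prime of norm at most $x$, then
\begin{equation}\label{lowerb}
\#\{\chi\in\cX\text{ with this tail}:\ \Nm\fq(\chi)\le2x\}\ge C_2\,x/\log x .
\end{equation}

The norm of the conductor of $\chi$ is $n_0\,\Nm\fq(\chi)$, where $n_0$ depends only on the tail. Let $\mathcal N(X)$ be the number of all characters of order $p$ whose conductor has norm at most $X$. Compare \eqref{upper} and \eqref{lowerb} with $x=X/n_0$, and sum over the tails which occur up to $X$. The number of exceptional $\chi\in\cX$ counted by $\mathcal N(X)$ is then at most
\[
(C_1/C_2)\,\varepsilon\,\mathcal N(2X)+O_\varepsilon(1).
\]
By Wright's theorem \cite{Wr}, $\mathcal N(X)\sim cX(\log X)^{b}$ for constants $c>0$ and $b\ge0$. So $\mathcal N(2X)=O(\mathcal N(X))$. As $\varepsilon$ was arbitrary and there are finitely many sets $\cX$, property (a) follows.
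\end{proof}

\section{Theorem \ref{main} in terms of descent on abelian varieties}

Let $A/k$ be an abelian variety, and put $V=T_pA\otimes_{\Z_p}\overline\Q_p$. By Faltings \cite{Fa}, $V$ is semisimple and its commutant is $\End_k(A)\otimes\overline\Q_p$. Its irreducible constituents are geometric.

\begin{lem}\label{balanced}
If $V'$ is an irreducible constituent of $V$, and $\omega$ is a character of $G_k$ of finite order, then $\delta(V'\otimes\omega)=0$.
\end{lem}

\begin{proof}
Let $u\in\End_k(A)$. For each embedding of $k$ in $\mathbb C$, the number $\tr(u\mid V)$ is twice the real part of the trace of $u$ on $\Lie(A)\otimes_k\mathbb C$. Summing over the embeddings gives
\[
\tr_\Q(u\mid\Lie A)=\tfrac12[k:\Q]\tr(u\mid V).
\]
If $v$ is real, the complex conjugation $c_v$ interchanges the two Hodge components of $H_1(A(\mathbb C),\mathbb C)$, while $u$ preserves them. Hence $\tr(c_vu\mid V)=0$. By linearity, both identities hold for an idempotent $u\in\End_k(A)\otimes\overline\Q_p$ with $uV=V'$.

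The space $\bigoplus_{v\mid p}D_{\rm dR}(V|_{G_v})/\mathrm{Fil}^0$ is functorially isomorphic to $\Lie(A)\otimes_\Q\overline\Q_p$. So the first identity gives $d_p(V')=\frac12[k:\Q]\dim V'$, and twisting by $\omega$ does not change $d_p$. The second identity shows that both eigenspaces of $c_v$ on $V'$ have dimension $\frac12\dim V'$. Hence $d_\infty(V'\otimes\omega)=\frac12[k:\Q]\dim V'$ too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{av}]
Put $k_n=k(\mu_{p^n})$ for $n\le\infty$. Every character of finite order of $\Gal(k_\infty/k)\subset\Delta\times\Gamma$ is the restriction of a product $\omega\eta$, where $\omega$ is one of the finitely many characters of $\Delta$. Apply Theorem~\ref{main} and Lemma~\ref{balanced} to each $V'\otimes\omega$. Negligible sets are stable under finite unions and under the maps $\chi\mapsto\chi^i$ with $p\nmid i$. So, for $\chi$ outside a negligible set, we have
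\[
H^1_f(k,V\otimes\chi^i\theta)=0\qquad(1\le i\le p-1)
\]
for all but finitely many characters $\theta$ of $\Gal(k_\infty/k)$ of finite order.

Now $T_pA^\chi\otimes\overline\Q_p=\bigoplus_{i=1}^{p-1}V\otimes\chi^i$. By \cite[3.11]{BK} and Shapiro's lemma,
\[
\mathrm{corank}_{\Z_p}\Sel_{p^\infty}(A^\chi/k_n)=\sum_\theta\sum_{i=1}^{p-1}\dim H^1_f(k,V\otimes\chi^i\theta),
\]
where $\theta$ runs over the characters of $\Gal(k_n/k)$. This proves (i).

In particular, the rank of $A^\chi(k_n)$ reaches its maximum at some finite $n$. By a theorem of Ribet \cite{Ri}, the torsion subgroup of $A^\chi(k_\infty)$ is finite, of order $m$ say. Any $x\in A^\chi(k_\infty)$ has a non-zero multiple in $A^\chi(k_n)$. So $\sigma x-x$ is torsion for every $\sigma\in\Gal(k_\infty/k_n)$, and therefore $mx\in A^\chi(k_n)$. Assertion (ii) now follows from the Mordell--Weil theorem.
\end{proof}

\section{Applications of Theorems \ref{main} and \ref{av}}

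The twisting characters may be taken from a subfield of the field of definition. For $p=2$ and the subfield $\Q$, this gives the following statement.

\begin{cor}\label{primes}
Let $A$ be an abelian variety over a number field $F$, and let $A^{(d)}$ be its quadratic twist by $d$. Then $A^{(d)}(F(\mu_{2^\infty}))$ is finitely generated for a set of squarefree integers $d$ of density one. The same holds for a set of prime numbers $d$ of density one among the primes.
\end{cor}

\begin{proof}
Apply Theorem~\ref{av} to $A'=\Res_{F/\Q}A$, with $k=\Q$ and $p=2$. We have $A'^{(d)}=\Res_{F/\Q}A^{(d)}$, so $A^{(d)}(F(\mu_{2^\infty}))$ is a direct factor of $A'^{(d)}(\Q(\mu_{2^\infty}))$. The two assertions come from properties (a) and (b) of a negligible set.
\end{proof}

It follows that the Mordell conjecture holds over the whole cyclotomic tower for almost all twists of a hyperelliptic curve.

\begin{cor}
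Let $f\in F[x]$ be a separable polynomial of degree at least $5$. For a set of squarefree integers $d$ of density one, and for a set of primes $d$ of density one, the curve $dy^2=f(x)$ has only finitely many points over $F(\mu_{2^\infty})$.
\end{cor}

\begin{proof}
Apply Corollary~\ref{primes} to the Jacobian of $y^2=f(x)$. If the twisted curve has a point over $F(\mu_{2^\infty})$, use it to embed the curve in its Jacobian. By finite generation, all such points are then defined over one number field. They are finite in number by Faltings \cite{Fa}.
\end{proof}

In the ordinary case, Mazur \cite{Ma} also conjectured that the Selmer group over the cyclotomic $\Z_p$-extension $k^{\rm cyc}$ is cotorsion.

\begin{cor}
Suppose that $A/k$ has good ordinary reduction at all primes above $p$. For every $\chi$ of order $p$ outside a negligible set, the Pontryagin dual of $\Sel_{p^\infty}(A^\chi/k^{\rm cyc})$ is a torsion module over $\Z_p[[\Gal(k^{\rm cyc}/k)]]$.
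\end{cor}

\begin{proof}
The twist $A^\chi$ has potentially good ordinary reduction above $p$. By the control theorem \cite{Ma,Gr}, its Selmer group over the $n$-th layer maps with finite kernel and cokernel to the corresponding invariants of $\Sel_{p^\infty}(A^\chi/k^{\rm cyc})$. If the dual had positive rank, the corank at the $n$-th layer would be at least $p^n$. This contradicts Theorem~\ref{av}(i).
\end{proof}

We end with an example of Theorem~\ref{main} in higher weight. Let $C$ be an elliptic curve over $k$ without complex multiplication over $\bar k$, let $m\ge1$, and put $V=(\mathrm{Sym}^{2m-1}T_pC)(1-m)\otimes\overline\Q_p$. This representation is irreducible by Serre's open image theorem. We have $d_p(V)=m[k:\Q]=d_\infty(V\otimes\chi)$ for every $\chi$. Hence, for every $\chi$ of order $p$ outside a negligible set, $H^1_f(k,V\otimes\chi\eta)$ vanishes for all but finitely many $\eta$.

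\begin{thebibliography}{99}

\bibitem{BK} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990, 333--400.

\bibitem{CC} F. Cherbonnier, P. Colmez, \emph{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques d'un corps local}, J. Amer. Math. Soc. 12 (1999), 241--268.

\bibitem{Co1} P. Colmez, \emph{$(\varphi,\Gamma)$-modules et repr\'esentations du mirabolique de $\mathrm{GL}_2(\Q_p)$}, Ast\'erisque 330 (2010), 61--153.

\bibitem{Co2} P. Colmez, \emph{Repr\'esentations de $\mathrm{GL}_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010), 281--509.

\bibitem{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

\bibitem{Gr} R. Greenberg, \emph{Galois theory for the Selmer group of an abelian variety}, Compositio Math. 136 (2003), 255--297.

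\bibitem{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004), 117--290.

\bibitem{Kida} Y. Kida, \emph{$l$-extensions of CM-fields and cyclotomic invariants}, J. Number Theory 12 (1980), 519--528.

\bibitem{Kim} B. D. Kim, \emph{Ranks of the rational points of abelian varieties over ramified fields, and Iwasawa theory for primes with non-ordinary reduction}, arXiv:1608.03315.

\bibitem{LL} A. Lei, M. F. Lim, \emph{Mordell--Weil ranks and Tate--Shafarevich groups of elliptic curves with mixed-reduction type over cyclotomic extensions}, arXiv:1911.10643.

\bibitem{LP} A. Lei, G. Ponsinet, \emph{On the Mordell--Weil ranks of supersingular abelian varieties in cyclotomic extensions}, arXiv:1807.07604.

\bibitem{Li} J. Li, \emph{On the $\lambda$-invariant of Selmer groups arising from certain quadratic twists of Gross curves}, arXiv preprint, 2021.

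\bibitem{Ma} B. Mazur, \emph{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. 18 (1972), 183--266.

\bibitem{Mi} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, 2006.

\bibitem{Mo} A. Morgan, \emph{Hasse principle for Kummer varieties in the case of generic $2$-torsion}, arXiv:2309.02374.

\bibitem{Ri} K. Ribet, \emph{Torsion points of abelian varieties in cyclotomic extensions}, Enseign. Math. 27 (1981), 315--319.

\bibitem{Ro} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984), 409--423.

\bibitem{Sm1} A. Smith, \emph{Governing fields and statistics for $4$-Selmer groups and $8$-class groups}, arXiv:1607.07860.

\bibitem{Sm2} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674, and its sequel, Part II.

\bibitem{Wr} D. Wright, \emph{Distribution of discriminants of abelian extensions}, Proc. London Math. Soc. 58 (1989), 17--50.

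\end{thebibliography}

\end{document}
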